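# Universality of the O(n) model on random maps via nested loops: arbitrary local weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the critical points of all O(n) loop models on planar maps with bounded face degrees and non-negative symmetric local weights, for every $n>0$. The ring generating function may have any number of poles. We obtain asymptotic equivalents for the partition function at large perimeter and at large volume. There are seven critical behaviours: the generic, dense and dilute ones known from the solvable models, their three duals, and branched polymers. All seven occur for each $n\le 2$. For $n\le2$, we then determine the phase diagram of the model on quadrangulations with arbitrary weights for straight and turning loops, which was left open by Borot, Bouttier and Guitter.

## 1. Introduction

In an O(n) loop model, a planar map carries disjoint loops, each with weight $n$. Two exponents describe its critical points. The perimeter exponent $a$ governs maps with a long boundary, and the string susceptibility $\gamma_{\rm str}$ governs maps with many vertices. For loops visiting triangles they were computed from matrix integrals [3,4]. With $n=2\cos\pi b$, one finds $a=2-b$ at dense points and $a=2+b$ at dilute points.

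The nested loop approach of Borot, Bouttier and Guitter [1,2] gives a functional equation for general loop weights. In [2], the possible values of $a$ were derived for quadrangulations under the assumption of a power law. In [1], the equation was solved when the ring generating function has a single pole, which covers loops with bending energy. Models with several poles were left open, starting with the general model on quadrangulations, together with the question of whether they have new critical points.

Later work has concentrated on one-pole models. Budd and Chen [5] proved the phase diagram for rigid loops. Borot, Bouttier and Duplantier [6] obtained volume asymptotics for loops with bending energy, and stated that the exponents are expected to be universal. Further results on rigid and triangular loops, including $n=2$, are in [7–10].

Here we determine both exponents for every local model, without solving the functional equation globally. Near the edge of the cut only one pole matters, and a change of variable reduces the equation to that of [3,4] with an unknown holomorphic right-hand side. Positivity then replaces the missing global information. Besides the expected classes we find dual ones, with $\gamma_{\rm str}\geq0$. Such exponents are known for touching surfaces [11], for $n>2$ [4,12] and for block-weighted maps [13]. What is new is the proof that the list is complete.

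Section 2 defines the models and states the classification. Section 3 studies the edge of the cut and gives the perimeter exponents. Section 4 gives the singular behaviour in the vertex weight. Section 5 treats quadrangulations and shows that all seven classes occur. The passage to coefficient asymptotics is postponed to Section 6, and Section 7 contains concluding remarks.

## 2. Local loop models

### 2.1. Definitions

We use the terminology of [1, Section 2]. A configuration has weight $t$ per vertex, $g_k^{(0)}\ge0$ per unvisited inner face of degree $k$, and $n>0$ times a ring weight per loop. Let $F_p(t)$ be the partition function with a boundary of length $p$, with $F_0=t$. Let $L(x,y)=\sum L_{k,l}x^ky^l$ count unrooted rings by outer and inner length; this is $\log H$ in [1]. By the gasket decomposition, $F_p$ also counts maps without loops, with face weights
$$g_k=g_k^{(0)}+nk\sum_{l\ge0}L_{k,l}F_l .\tag{2.1}$$

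We call the model *local* if finitely many $g_k^{(0)}$ are non-zero and
$$L=-\log D+L^{(0)},\qquad D=\det\big(1-K(x,y)\big).\tag{2.2}$$
Here $K$ is a finite, irreducible, non-constant transfer matrix, and $K(0,0)$ has spectral radius less than 1. The entries of $K$, and the correction $L^{(0)}$, are polynomials with non-negative coefficients. We require $D$ and $L^{(0)}$ to be symmetric in $x,y$.

Arbitrary symmetric weights on visited faces of bounded degree correspond to a $1\times1$ matrix, and bending energy to a $2\times2$ matrix.

Let $t_c$ be the supremum of the $t$ for which all $F_p$ are finite. We assume $t_c>0$. There is a unique $x_*>0$ at which $K(x_*,x_*)$ has spectral radius 1. Replacing $(t,g_k^{(0)},L)$ by $(t/x_*^2,\ x_*^{k-2}g_k^{(0)},\ L(x_*x,x_*y))$ multiplies $F_p$ by $x_*^{-p-2}$. **We normalize $x_*=1$.**

The model is *bipartite* if $g_k=0$ for all odd $k$. In that case all lengths and Fourier indices below are taken even. Set
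$$\nu=\begin{cases}2n&\text{if the model is bipartite and $D$ is even in each variable,}\\ n&\text{otherwise,}\end{cases}\qquad b=\frac1\pi\arccos\frac\nu2 .$$
The twisting loops of [1] are an example of the first case.

We write $X\simeq Y$ when $X/Y$ has a finite positive limit. A dot denotes $d/dt$.

### 2.2. The classification

Call the critical point *standard* if $\dot F_2(t_c)<\infty$, and *dual* otherwise.

**Theorem 1.** *In every local model, $t_c$ and the $F_p(t_c)$ are finite. For $t<t_c$ we have $F_p\simeq\gamma^pp^{-3/2}$ as $p\to\infty$, with $\gamma=\gamma(t)<1$. At the critical point,*
$$F_p(t_c)\simeq\gamma^p p^{-a}\quad(p\to\infty),\qquad [t^N]F_p\simeq t_c^{-N}N^{\gamma_{\rm str}-2}\quad(N\to\infty,\ p\ge1\text{ fixed}).$$
*Here $N$ runs over an arithmetic progression outside which the coefficients vanish. The exponents are:*

| type | $\gamma(t_c)$ | $a$ | $\gamma_{\rm str}$, standard | $\gamma_{\rm str}$, dual |
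|---|---|---|---|---|
| branched | $<1$ | $3/2$ | does not occur | $1/2$ |
| generic | $<1$ | $5/2$ | $-1/2$ | $1/3$ |
| dense | $1$ | $2-b$ | $-b/(1-b)$ | $b$ |
| dilute | $1$ | $2+b$ | $-b$ | $b/(1+b)$ |

*The last two rows require $\nu\le2$. For $\nu=2$ they have two corrections: $F_p(t_c)$ has an extra factor $\log p$ at dense points, and $[t^N]F_p$ has an extra factor $(\log N)^{-2}$ at standard points.*

*For every $n\in(0,2]$, each of the seven cases occurs in a model with $\nu=n$.*

### 2.3. Reminders and first consequences

Set $T=\sqrt R$, $P_{p,j}=[z^j](S+Tz+T/z)^p$ and $P_p=P_{p,0}$. The following facts are proved in [1, Section 6] whenever pointed rooted maps have finite total weight, which is equivalent to the finiteness of $R$ and $S$.

First, there are series $R,S$ in $t$ and the $g_k$, with non-negative coefficients, such that
$$R=t+T\sum_k g_kP_{k-1,1},\qquad S=\sum_kg_kP_{k-1}.\tag{2.3}$$
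We have $S=0$ exactly in the bipartite case.

Second, the $F_p$ are the moments of a continuous density $\rho$ on $I=[\gamma_-,\gamma_+]$, where $\gamma_\pm=S\pm2T$. This density is positive inside $I$ and vanishes at the endpoints. We write $\gamma=\gamma_+$. The potential $V=x^2/2-\sum g_kx^k/k$ has radius of convergence at least $\gamma$. The Stieltjes transform $W$ of $\rho$ satisfies $W(x+i0)+W(x-i0)=V'(x)$ inside $I$. We define $V_0$ in the same way as $V$, from the $g_k^{(0)}$.

Third, put $J_j=\sum_k(k-1)g_kP_{k-2,j}$ and $M_\pm=1-J_0\mp J_1$. Let $[u]$ indicate that the vertex weight is lowered to $u<t$ while the $g_k$ are frozen. Then
$$F_p=\int_0^tP_p[u]\,du,\qquad T[u]\,M_+[u]\,\frac{d\gamma[u]}{du}=1.\tag{2.4}$$
The last identity combines the two differentiated relations of [1, Section 6.3]. It implies $M_+\ge0$.

These facts apply for $t<t_c$. We claim that $\gamma\le1$. Otherwise take $1<y<\gamma$. Then $F_l\ge cy^l$ for even $l$, so (2.1) and symmetry give $\sum_{k,l\text{ even}}L_{k,l}y^{k+l}<\infty$. Now split $(K^m)_{11}$ into its four parity classes. This shows that the part of $(K^{2m})_{11}$ which is even in both variables is at least $\frac14\big((K^m)_{11}\big)^2$ at $(y,y)$. That quantity grows exponentially along a subsequence, a contradiction. Repeating a closed walk of $K$ also shows that $L_{k,l}>0$ for some even $k,l$, both arbitrarily large.

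Since $R\ge t$, we get $t_c\le1/4$. By monotone convergence, all the facts above hold at $t_c$. Strict monotonicity in $t$ gives $\gamma<1$ and $M_+>0$ for $t<t_c$. In the non-bipartite case, $\gamma_->-\gamma$ and $M_->M_+$, also at $t_c$.

By the Perron–Frobenius theorem, $D$ vanishes in the closed unit bidisc only where $|x|=|y|=1$. Moreover $D(1,1)=0$ and $\partial_xD(1,1)=\partial_yD(1,1)\ne0$. So if $\gamma<1$, then $V$ is holomorphic beyond the unit disc, and the usual one-cut formula holds:
$$\rho(x)=\frac{Q(x)}{2\pi}\sqrt{(\gamma_+-x)(x-\gamma_-)},\qquad Q(x)=\int_0^\pi\frac{V'(x)-V'(y)}{x-y}\frac{d\varphi}\pi,\tag{2.5}$$
where $y=S+2T\cos\varphi$. An integration by parts gives $Q(\gamma_\pm)=M_\pm$.

## 3. The functional equation near the edge of the cut

### 3.1. The linear problem

Fix $t\le t_c$ and a polynomial $f=\sum f_kx^k$. A *solution with source $f$* is a finite real measure $\sigma$ on $I$ such that, almost everywhere on $I$,
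$$-2\int\log|x-y|\,d\sigma(y)=U(x)+\text{const},\qquad U(x)=\sum_k U_kx^k=f(x)+n\int L(x,y)\,d\sigma(y).\tag{3.1}$$
In the bipartite case we require $f$ and $\sigma$ to be even. We write $\sigma_p$ for the moments, $\|\sigma\|$ for the total variation and $G$ for the Stieltjes transform.

Thus $\rho$ is a solution with source $-V_0$. By (2.5), for $t<t_c$ the derivative $\mu=\dot\rho$ is a solution with source 0 and mass 1.

Put $x=S+2T\cos\varphi$ and $y=S+2T\cos\varphi'$. Since $\log|x-y|=\log T-2\sum_{j\ge1}\cos j\varphi\cos j\varphi'/j$, equation (3.1) is equivalent to
$$\hat\sigma_j:=\int\cos j\varphi\,d\sigma=\frac j2\sum_kU_kP_{k,j},\qquad j\ge1.\tag{3.2}$$
Hence
$$\sigma_p=\sigma_0P_p+(Cf)_p+(B\sigma)_p,\qquad C_{p,k}=\sum_{j\ge1}jP_{p,j}P_{k,j},\qquad B=nCL .\tag{3.3}$$
The sums converge absolutely, even if $\gamma=1$, because $L(|x|,1)$ is integrable in $\varphi$. Each $C_{p,k}$ is a polynomial in $R,S$ with non-negative coefficients, and is positive for $p,k\ge1$. For fixed $k\geq1$, Laplace's method gives
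$$P_p\simeq C_{p,k}\simeq\gamma^pp^{-1/2}.\tag{3.4}$$
If $\gamma<1$, then $\sigma$ has an analytic density with respect to $d\varphi/\pi$. Its values at $\gamma_\pm$ are
$$m_\pm(\sigma)=\sigma_0+2\sum_{j\ge1}(\pm1)^j\hat\sigma_j .\tag{3.5}$$

Summing (3.2) over $j$, after an integration by parts, gives the classical inversion formula
$$\sqrt{(x-\gamma_-)(x-\gamma_+)}\;G(x)=\sigma_0+\frac1{2\pi}\int_I\frac{U'(y)\sqrt{(\gamma_+-y)(y-\gamma_-)}}{x-y}\,dy .\tag{3.6}$$
In the unit disc, $U'(y)=O\big(\mathcal N/(1-|y|)\big)$, where $\mathcal N=\|\sigma\|+\sum k|f_k|$. Therefore the right side of (3.6) is $O(\mathcal N)$ outside any fixed neighbourhood of $\pm1$. This holds up to both sides of the cut, uniformly for $t$ near $t_c$. If $\gamma=1$, bending the path of integration away from $x$, inside an angle at 1, gives
$$G(x)=O(1/|x-1|).\tag{3.7}$$

A sequence of solutions at parameters $t_i\uparrow t_c$ is called *convergent* if the measures converge weakly and the sources converge with bounded degree. Then $U'$ converges locally uniformly in the unit disc. By dominated convergence, the limit is a solution at $t_c$, and the right side of (3.6) converges uniformly away from $\pm1$.

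### 3.2. Reduction to a single pole

Suppose that $\gamma(t_c)=1$ and that $t$ is close to $t_c$. Near $(1,1)$, the equation $D=0$ defines an analytic function $y=s(x)$. By symmetry, $s$ is an involution with $s'(1)=-1$. In the local coordinate
$$\xi=\tfrac12\big(x-s(x)\big)$$
it becomes $\xi\mapsto-\xi$. We work in a small fixed disc $|\xi|\le r$. There the cut is $[-r,-\epsilon]$, with $\epsilon=-\xi(\gamma)$.

For $x$ in this disc and $y\in I$, the kernel $\partial_xL$ equals $-s'(x)/(s(x)-y)$ up to a bounded term holomorphic in $x$. The only exception arises when the model is bipartite and $D(1,-1)=0$.

In that case the equality case of Wielandt's theorem shows that $K(1,-1)$ is diagonally conjugate to $K(1,1)$. Since the coefficients are non-negative, the same conjugation takes $K(x,-y)$ to $K(x,y)$. So $D$ is even in each variable. The second pole, at $y=-s(x)$, then doubles the contribution of the first, because $\sigma$ is even. This is the case $\nu=2n$.

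In all cases, $w=G\,dx/d\xi$ satisfies
$$w(\xi+i0)+w(\xi-i0)+\nu\,w(-\xi)=v(\xi),\qquad -r<\xi<-\epsilon .\tag{3.8}$$
Here $v$ is holomorphic in the disc, is $O(\mathcal N)$, and converges along convergent sequences.

To solve (3.8) we use the scaling functions of [3] and a local version of the two-function basis of [4]. Put $\xi=\epsilon\cos\vartheta$ and
$$E_\lambda=\sum_\pm\Big(\frac{\xi\pm\sqrt{\xi^2-\epsilon^2}}2\Big)^\lambda=2(\epsilon/2)^\lambda\cos\lambda\vartheta ,$$
so that $E_\lambda=\xi^\lambda$ when $\epsilon=0$. On the cut, $E_\lambda(\xi+i0)+E_\lambda(\xi-i0)=2\cos(\pi\lambda)E_\lambda(-\xi)$.

For $\nu<2$, define
$$E_\pm=E_{1\pm b},\qquad\delta=(\epsilon/2)^{2b},\qquad e=\frac{E_+-\delta E_-}{\xi^2-\epsilon^2}=(\epsilon/2)^{b-1}\frac{\sin b\vartheta}{\sin\vartheta}.$$
For $\nu=2$, define
$$E_+=\partial_\lambda E_\lambda|_{\lambda=1},\quad E_-=\partial^2_\lambda E_\lambda|_{\lambda=1},\quad\delta=\frac1{\log(2/\epsilon)},\quad e=\frac{\xi+\delta E_+}{\xi^2-\epsilon^2}=\frac\delta\epsilon\,\frac\vartheta{\sin\vartheta}.$$
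At $\epsilon=0$, the triple $(e,E_-,E_+)$ is $(\xi^{b-1},\xi^{1-b},\xi^{1+b})$ in the first case and $(\xi^{-1},\xi\log^2\xi,\xi\log\xi)$ in the second.

**The edge lemma.** *If $\gamma(t_c)=1$, then $\nu\le2$. Every solution has the form*
$$w=A\,e+\phi\,E_-+\psi\,E_++h,\tag{3.9}$$
*where $A$ is a constant, $\phi,\psi,h$ are holomorphic in the disc, and $\phi,\psi$ are even. Along a convergent sequence, $A,\phi,\psi$ converge uniformly to those of the limit.*

*Proof.* Split $v$ into even and odd parts. A particular solution of (3.8) is
$$\frac{v_{\rm ev}}{2+\nu}+\frac{v_{\rm odd}}{2-\nu}\quad(\nu\ne2),\qquad \frac{v_{\rm ev}}4-\frac{v_{\rm odd}}{2\pi^2\xi}E_-\quad(\nu=2).$$
Subtract it from $w$ to get a solution $w_0$ of the homogeneous equation. Two further homogeneous solutions are $(w_1,w_2)=(E_{1-b},E_{1+b})$ for $\nu\neq2$, and $(w_1,w_2)=(\xi,E_+)$ for $\nu=2$.

For homogeneous solutions, the odd function $[w_i,w_j]=w_i(\xi)w_j(-\xi)-w_i(-\xi)w_j(\xi)$ changes sign across the cut and its mirror image. A trigonometric computation gives
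$$[w_1,w_2]=-2\sin(\pi b)\,\xi\sqrt{\epsilon^2-\xi^2},$$
with $\pi$ in place of $2\sin\pi b$ when $\nu=2$. Hence
$$w_0=p_1w_1+p_2w_2,\qquad p_1=\frac{[w_0,w_2]}{[w_1,w_2]},\quad p_2=\frac{[w_1,w_0]}{[w_1,w_2]},\tag{3.10}$$
where $p_1,p_2$ are even and holomorphic away from $\pm\epsilon$.

If $\epsilon>0$, choose $A$ so that $w_0-Ae$ is bounded at $-\epsilon$. Its coefficients in (3.10) are $O(|\xi^2-\epsilon^2|^{-1/2})$, so their singularities are removable. This gives (3.9).

If $\epsilon=0$, then $p_1,p_2$ are meromorphic by (3.7). For $\nu>2$, the number $b$ is imaginary. The leading term of $\rho$ at the edge would then be a non-zero multiple of $|\xi|^j\cos(|b|\log|\xi|+c)$, which contradicts $\rho>0$. So $\nu\le2$. The leading terms of $p_1w_1$ and $p_2w_2$ cannot cancel. The only polar term compatible with (3.7) is a multiple of $e$, which again gives (3.9).

In both cases, $A$ is the integral over $|\xi|=r$ of $\xi p_2/2\pi i$ if $\nu<2$, and of $\xi p_1/2\pi i$ if $\nu=2$. Along a convergent sequence, all terms of (3.10) converge uniformly on this circle. The maximum principle finishes the proof. ∎

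### 3.3. The perimeter exponents

We first show that, at $t_c$,
$$F_p\ge c\,\gamma^pp^{-5/2}.\tag{3.11}$$
The function $J_0+J_1$ has positive derivative in $T$, and also in $S$ if $S>0$. Since $M_+\ge0$, this gives $M_+[u]\ge c(\gamma-\gamma[u])$ for $u$ near $t_c$. By (2.4), $\gamma-\gamma[u]=O(\sqrt{t_c-u})$. Restricting the integral in (2.4) to $u>t_c-p^{-2}$ proves (3.11).

If $\gamma<1$ and $M_+>0$, then (2.5) gives the exponent $3/2$. This covers all $t<t_c$. If $\gamma<1$ and $M_+=0$, then (3.11) forces the zero of $Q$ at $\gamma$ to be simple, so $a=5/2$.

If $\gamma=1$, apply the transfer theorems [14] to (3.9). The functions $e,E_-,E_+$ contribute to the moments terms of respective orders
$$p^{-b},\qquad p^{-2+b}\ \ (p^{-2}\log p\text{ if }\nu=2),\qquad p^{-2-b}.$$
Each extra factor $\xi^2$ gains $p^{-2}$. For $\rho$, we have $A=0$ when $t<t_c$, hence also at $t_c$. By (3.11), $\phi(0)$ and $\psi(0)$ cannot both vanish. So the point is dense if $\phi(0)\ne0$, and dilute otherwise. This proves the perimeter asymptotics of Theorem 1.

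From now on, set $\beta=b$ when $\gamma=1$. When $\gamma<1$, set $\beta=1/2$, and use $A=m_+$ unless $A$ is already defined by (3.9). Where both are defined, they differ by a positive factor. For every solution,
$$\sigma_p=(cA+o(1))\,\gamma^pp^{-\beta}\ \text{ with }c>0,\qquad\text{and}\quad \sigma_p=o(\gamma^pp^{-1/2})\ \text{ if }A=0.\tag{3.12}$$

## 4. The approach to the critical point

### 4.1. Positive solutions

Call a non-zero solution *positive* if its moments and the coefficients of its source are non-negative. The measure itself may be signed. By (3.2) and (3.5), a positive solution has $|m_-|\le m_+$ when $\gamma<1$.

**The positivity lemma.** *Fix $t\le t_c$ and a positive solution $\sigma$.*

*(a) We have $A>0$, and $\sigma_p\ge c\gamma^pp^{-\beta}$ for all $p\ge1$, with $c>0$.*

*(b) If $\sigma$ has source 0, and $\sigma'\ne0$ is a solution with source 0 and mass 0, then $\sigma$ is a multiple of $\sigma'$.*

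*Proof.* We have $\sigma_p=\sigma_0P_p+\sum_{k\ge1}C_{p,k}U_k$, where $\sigma_0$ and the $U_k$ are non-negative and not all zero. So $\sigma_p\ge c\gamma^pp^{-1/2}$ by (3.4), and (a) follows from (3.12).

For (b), consider the real $z$ for which $\sigma-z\sigma'$ has non-negative moments. They form a closed interval containing 0, with at least one finite endpoint. If $\sigma-z\sigma'$ were non-zero at that endpoint, (a) and (3.12) would allow us to move $z$ beyond it. ∎

Let $t<t_c$. Iterating (3.3) shows that $\sum_NB^NP$ is bounded by the moment sequence of $\mu$. By (3.4), so is $\sum_NB^NC_{\cdot,p}$, up to a constant factor which is uniform near $t_c$. Inserting either sequence in the right side of (3.2) constructs a solution having that sequence as its moments.

The first solution has source 0 and mass 1, so it equals $\mu$ by (b). Thus
$$\dot F_p=\Phi_p(R,S),\qquad\Phi=\sum_{N\ge0}B^NP .\tag{4.1}$$
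The series $\Phi_p$ has non-negative coefficients and does not involve the $g_k^{(0)}$.

The second solution, denoted $\sigma^{(p)}$, has source $x^p$ and mass 0. Since $B^NC$ is symmetric,
$$\mu_p=P_p+n\sum_{k,l}\sigma^{(p)}_kL_{k,l}P_l.\tag{4.2}$$

**The convergence lemma.** *Let $\Omega=\dot F_2$. As $t\uparrow t_c$, both $\mu/\Omega$ and $\sigma^{(p)}/\Omega$ converge to positive solutions.*

*Proof.* If a convergent sequence has limit 0, then its total variation tends to 0. Away from $\pm1$ this follows from (3.6), since the limiting $U'$ vanishes. Near $\pm1$ it follows from the edge lemma, since the jumps of $e$ and $E_\pm$ have bounded $L^1$ norm as $\epsilon\to0$.

Let $\sigma$ be $\mu$ or $\sigma^{(p)}$, so that $\sigma_2=O(\Omega)$. Suppose $\|\sigma\|/\Omega$ is unbounded. Then a subsequence of $\sigma/\|\sigma\|$ converges to a solution with source 0, non-negative moments and second moment 0. By (a) this limit is zero, which contradicts the previous paragraph. Hence $\|\sigma\|=O(\Omega)$.

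In the standard case, convergence follows because the moments increase with $t$.

In the dual case, each limit point of $\mu/\Omega$ has source 0, mass 0 and second moment 1. By (b) there is only one, say $\mu^*$. Each limit point of $\sigma^{(p)}/\Omega$ is then $z\mu^*$ for some $z$. Dividing (4.2) by $\Omega$ and using dominated convergence gives $\mu^*_p=zn\sum\mu_k^*L_{k,l}P_l$. This determines $z$ and shows that $z>0$. ∎

### 4.2. Variational formulas

Let $t<t_c$, and write $m_\pm=m_\pm(\mu)$. Differentiating (2.5) gives
$$\dot\gamma_\pm=\pm\frac{m_\pm}{TM_\pm}.\tag{4.3}$$

We shall use the following identity twice. Let $Y_1,Y_2$ be holomorphic off $I$, with $Y_1Y_2=O(x^{-2})$ at infinity. Suppose that near $I$ we have $Y_i=Y_i^{\rm r}+Y_i^{\rm s}$, where $Y_i^{\rm r}$ is holomorphic and $Y_i^{\rm s}/\sqrt{(x-\gamma_-)(x-\gamma_+)}$ is meromorphic with poles at most at $\gamma_\pm$. Since $\oint Y_1Y_2=0$ around $I$,
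$$\frac1{2\pi i}\oint\big(Y_1^{\rm r}Y_2+Y_1Y_2^{\rm r}\big)\,dx=-\sum_\pm\operatorname*{Res}_{\gamma_\pm}Y_1^{\rm s}Y_2^{\rm s}.\tag{4.4}$$

Take $Y_1=\int\log(x-y)\,d\sigma^{(p)}(y)$ and $Y_2=\ddot W$. Then
$$2Y_1^{\rm r}=\text{const}-x^p-n\sum L_{k,l}x^k\sigma_l^{(p)},\qquad 2Y_2^{\rm r}=-n\,\partial_x\sum L_{k,l}x^k\ddot F_l .$$
The terms containing $L$ cancel by symmetry, so the left side of (4.4) is $-\ddot F_p/2$. The residue at $\gamma_\pm$ is $\pm m_\pm m_\pm(\sigma^{(p)})\dot\gamma_\pm/4T$. With (4.3), we obtain a formula of Rauch type:
$$\ddot F_p=\frac1{2R}\sum_\pm\frac{m_\pm^2\,m_\pm(\sigma^{(p)})}{M_\pm}.\tag{4.5}$$

### 4.3. The volume exponents

If $\gamma(t_c)=1$, keep $\epsilon$ and $\delta$ from Section 3.2. Otherwise set $\epsilon=\delta=\gamma(t_c)-\gamma(t)$. Write $\delta'=d\delta/d\epsilon$, and let $\beta$ denote its value at $t_c$.

The coefficient of $(\xi+\epsilon)^{-1/2}$ in $e$ is $\simeq\sqrt{\delta'}$. So in all cases, the lemmas of Section 4.1 give
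$$m_+\simeq m_+(\sigma^{(p)})\simeq\Omega\sqrt{\delta'}.\tag{4.6}$$

In the bipartite case, the two terms of (4.5) are equal. Otherwise, (3.6) shows that $m_-/\Omega$ converges, both for $\mu$ and for $\sigma^{(p)}$. The ratios $m_-/m_+$ therefore have limits in $[-1,1]$, while $M_+/M_-$ has a limit less than 1. So no cancellation occurs, and (4.3) and (4.5) yield
$$\ddot F_p\simeq\Omega^2|\dot\delta|,\qquad\dot R\simeq|\dot\epsilon|\simeq\frac{\Omega\sqrt{\delta'}}{M_+}.\tag{4.7}$$
Likewise $\dot S\simeq|\dot\epsilon|$ in the non-bipartite case. Taking $p=2$ and integrating, we find $\Omega\simeq1/\delta$ at dual points. At standard points, $\Omega\simeq1$.

It remains to estimate $M_+$. At a branched point, $M_+\simeq1$.

At a generic point, $-\dot M_+$ is a positive combination of $\dot T$ and $\dot S$, plus a term $O(\Omega)$ coming from the $\dot g_k$. By (4.7), $\Omega=o(|\dot\epsilon|)$. Hence $M_+\simeq\epsilon$.

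If $\gamma(t_c)=1$, apply (3.9) to $\rho$. The coefficients of $(\xi+\epsilon)^{1/2}$ in $E_-$ and in $-E_+$ are $\simeq\epsilon^{1/2+b}/\delta$ and $\simeq\epsilon^{1/2+b}$ respectively. At a dense point the first dominates, so $M_+\simeq\epsilon^{1/2+b}/\delta$.

At a dilute point we need to control $\phi(\epsilon)$. Since $M_+\le1$, (4.7) gives $\|\mu\|=O(|\dot\epsilon|)$. So on the circle $|\xi|=r$, the functions $w$ and $v$ attached to $\rho$ are within $O(\epsilon)$ of their limits. By the formulas in the proof of the edge lemma, the same holds for $\phi$. Its limit vanishes at 0, so $\phi(\epsilon)=O(\epsilon)=o(\delta)$. Therefore $M_+\simeq\epsilon^{1/2+b}$.

If $\beta>0$, we have found $M_+\simeq\epsilon^{a-3/2}$ and $\delta\simeq\epsilon^{2\beta}$ in every case. Integrating (4.7) gives
$$t_c-t\simeq\epsilon^{a\mp\beta},\qquad\ddot F_p\simeq(t_c-t)^{-1-\gamma_{\rm str}},\qquad\gamma_{\rm str}=\mp\frac{2\beta}{a\mp\beta},\tag{4.8}$$
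with upper signs at standard points and lower signs at dual points. These are the values in the table.

If $\beta=0$, then $t_c-t\simeq\epsilon^2|\log\epsilon|^j$ with $j\in\{0,1,2\}$, and
$$\ddot F_p\simeq\frac1{(t_c-t)\log^2(t_c-t)}\ \ \text{(standard)},\qquad\ddot F_p\simeq\frac1{t_c-t}\ \ \text{(dual)}.\tag{4.9}$$
Section 6 converts (4.8) and (4.9) into coefficient asymptotics.

### 4.4. Branched points are dual

Suppose that $\gamma<1$, $M_+>0$ and $\Omega<\infty$ at $t_c$. Fix $\gamma<y<1$ and consider sequences $F=(F_p)_{p\ge1}$ with norm $\sup|F_p|/y^p$.

Given $(t,F)$ near the critical values, define $g$ by (2.1), solve (2.3), and take the moments of (2.5). The Jacobian of (2.3) is $M_+M_-\ne0$, so this map is analytic. By the computation leading to (3.3), its differential in $F$ is $B$.

The operator $B$ is compact, since its range consists of sequences which are $O(\gamma^p)$. A non-zero fixed vector would give a solution with source 0 and mass 0. Part (b) of the positivity lemma excludes this, because $\mu$ has mass 1. So $1-B$ is invertible.

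By the implicit function theorem, all the $F_p$ extend analytically to a common neighbourhood of $t_c$. By Pringsheim's theorem, this contradicts the definition of $t_c$.

## 5. The O(n) loop model on quadrangulations: phase diagram

### 5.1. Statement

Give weights $g,h_1,h_2\geq0$ to empty squares, squares crossed straight and squares with a turn. Then
$$V_0=\frac{x^2}2-\frac{gx^4}4,\qquad D=1-h_1xy-h_2(x^2+y^2),\qquad L^{(0)}=0 .$$
Our normalization is $h_1+2h_2=1$. We have $S=0$ and $\gamma^2=4R$.

By (4.1), (3.2) and (3.5), the $\Phi_p$ and $m=m_+$ are explicit series in $R$, independent of $g$. Set $\alpha=4h_2$, $\kappa=2h_2-h_1$, and
$$Z=3\alpha\Phi_2-4\kappa\Phi_4,\qquad\Gamma=\frac{\alpha-2\kappa\Phi_2}{Z},\qquad g^*=\Gamma(1/4).$$
If $\Phi_2(1/4)=\infty$, put $g^*=-\infty$.

**Theorem 2.** *Let $0<n\le2$.*

*(i) The critical point is always standard. It is dense for $g<g^*$, dilute for $g=g^*$ and generic for $g>g^*$.*

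*(ii) For $t\le t_c$ and all even $p\ge0$,*
$$F_p=\int_0^R\Phi_p(\varrho)\,\frac{Z(\varrho)\,(\Gamma(\varrho)-g)}{(\alpha-4\kappa\varrho)\,m(\varrho)^2}\,d\varrho .$$
*The case $p=0$ determines $R$ from $t=F_0$. In particular, $t_c$ is affine in $g$ on $[0,g^*]$.*

*(iii) We have $g^*>0$ if $h_1\ge h_2$, or if $n\le1$ and $h_1>0$. For each $n>1$, we have $g^*<0$ when $h_1/h_2$ is small enough.*

The model of [1], with unit vertex weight and $h=h_1+2h_2$, corresponds to the parameters $(h,g/h)$ in place of $(t,g)$. So at fixed $h_1/h_2$, its non-generic critical line is an arc of a parabola.

As a check, take $h_1=0$ and $n\to0$. Then $\Phi_2(1/4)=1/2$ and $\Phi_4(1/4)=3/8$, so $g^*=2/3$. This agrees with the dilute point $(g,h_2)=(1/12,1/16)$ of [1].

### 5.2. An identity for the edge coefficients

Let $q(x)=\alpha-\kappa x^2$ and $\mathcal D=q\,\partial_x^2+\frac12q'\partial_x$. From $(\partial_xD)^2=q(y)-4h_2D$ we find
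$$\mathcal DL=\frac{q(x)q(y)}{D^2}-\frac{2\alpha h_2+\kappa h_1xy}{D},$$
which is symmetric in $x$ and $y$.

For $t<t_c$, apply (4.4) to $Y_1=\dot W$ and $Y_2=qW'+\frac12q'W$. The left side equals
$$\tfrac12\int\mathcal DV\,d\mu-\tfrac12\int\mathcal D\dot V\,d\rho=\tfrac12\int\mathcal DV_0\,d\mu ,$$
by the symmetry just noted. Each residue is $-q(\gamma)M_+m/4$. Therefore
$$\alpha-2\kappa\Phi_2-gZ=q(\gamma)\,M_+\,m.\tag{5.1}$$
The right side is positive, since $q(\gamma)=4h_2(1-\gamma^2)+\gamma^2$. By (4.3), $M_+=m/\dot R$. Together with (4.1), this proves the formula in (ii).

### 5.3. Proof of the phase diagram

We need two bounds. First, $P_4=3RP_2$ and
$$C_{4,k}=8R^2P_{k,2}+4R^2P_{k,4}\le12R^2P_{k,2}=6R\,C_{2,k}.$$
Hence $\Phi_4<\frac32\Phi_2$ whenever $0<R\le1/4$ and $\Phi_2$ is finite. Since $2\kappa\le\alpha$, this gives $Z>0$.

Second, take $R=1/4$ and let $\mathbf 1$ be the constant sequence on even indices. We have
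$$D(x,1)D(x,-1)=(1-x^2)\big((h_1+h_2)^2-h_2^2x^2\big).$$
Define $\omega\in[0,1]$ by $\omega+1/\omega=4(1+h_1/h_2)^2-2$, with $\omega=0$ if $h_2=0$. Expanding the logarithm of this product in a Fourier series gives
$$(B\mathbf 1)_p=n\sum_{j\ge1}(1+\omega^j)P_{p,2j}.$$
Now $2\sum_{j\ge1}P_{p,2j}=1-P_p$ and $P_{p,2j}\le P_p$. If $n\le1$, it follows that $B\mathbf1\le\mathbf1-P$. If $h_1\ge h_2$, then $\omega<1/13$ and $B\mathbf 1\le\mathbf 1-\frac56P$. Iterating, we obtain
$$\Phi_p(1/4)\le1\quad(n\le1),\qquad\Phi_p(1/4)\le6/5\quad(h_1\ge h_2).\tag{5.2}$$

If $\kappa>0$, then (5.1) gives $\Phi_2<\alpha/2\kappa$ for all $t<t_c$. If $\kappa\le0$, then (5.2) applies. So the critical point is standard.

Let $R_c=R(t_c)$. By (5.1), $\Gamma>g$ on $(0,R_c)$. By Section 4.3, $M_+m$ is $\simeq1$ at a dense point, $\simeq\delta$ at a dilute point, and $\simeq\epsilon$ at a generic point. So there are two alternatives:

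- $R_c=1/4$. The point is dense with $g<g^*$, or dilute with $g=g^*$.
- $R_c<1/4$. The point is generic, $\Gamma(R_c)=g$, and $\Gamma$ has a negative left derivative at $R_c$.

It remains to exclude the second alternative when $0\le g\le g^*$. In that case $\Gamma$ is continuous and non-negative on $(0,1/4]$, and differentiable inside. It would drop below $g\leq\Gamma(1/4)$ just after $R_c$. It would therefore attain its minimum $g_0\ge0$ at an interior point $R_0$.

The model with weight $g_0$ would have $R_c\le R_0<1/4$. So $\Gamma$ would take its minimum value with a non-zero derivative, which is absurd. This proves (i). Since $R_c=1/4$ on $[0,g^*]$, it also completes (ii).

If $\kappa\le0$, then $g^*>0$. If $\kappa>0$, then $g^*$ has the sign of
$$\frac{2h_2}{2h_2-h_1}-\Phi_2(1/4).$$
So the first claim of (iii) follows from (5.2).

Finally, suppose that $g^*\ge0$ along a sequence $h_1\to0$. By Fatou's lemma, $\Phi_2(1/4)\le1$ at $h_1=0$, so $g^*\geq 0$ there too. By (i), the model with $h_1=g=0$ then has $\gamma(t_c)=1$. The edge lemma forces $\nu=2n\le2$. This proves (iii). ∎

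### 5.4. Realization of the dual points

Theorem 2 with $h_1=h_2$ realizes the three standard classes. For the four dual ones we use the mechanism of [11].

Start from a subcritical, generic, dense or dilute point $(t_0,g_0)$ of that model, and add $L^{(0)}=\chi x^2y^2$. This reweights one ring. It amounts to an extra weight $u$ per face of degree two, equal to $2n\chi$ times the new $F_2$.

For fixed $u$, each uncrossed edge receives a factor $1/(1-u)$. By Euler's relation, the partition functions become
$$Y_p(u)=(1-u)\,F_p\Big(\frac t{1-u},\frac g{1-u}\Big).$$
By induction on the nesting depth of the new rings, the actual $u$ is the least non-negative solution of $u=2n\chi Y_2(u)$.

Let $\Xi=(t\partial_t+g\partial_g-1)F_2$ at $(t_0,g_0)$. It is positive, and it is finite because $\dot F_2$ is. Choose
$$2n\chi=1/\Xi,\qquad z=\frac{\Xi}{\Xi+F_2(t_0,g_0)},\qquad(t,g)=(zt_0,zg_0).$$
Then $u=1-z$ is a solution at which $2n\chi Y_2'=1$. By strict convexity it is the least one. The new partition functions are $zF_p(t_0,g_0)$, so the perimeter asymptotics keep their form.

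If $\dot u$ were finite, differentiating the equation for $u$ would give $\dot u=2n\chi\,\partial_tY_2+\dot u$, which is impossible. So the new point is critical and dual.

## 6. Coefficient asymptotics

We now deduce the volume asymptotics from (4.8) and (4.9). No continuation beyond $|t|\le t_c$ is needed. We use Karamata's theorems, the monotone density theorem and Potter's bounds [15].

### 6.1. Comparison with the real axis

Write (2.1) and (2.3) as $X=\Psi(t,X)$, where $X=(R,S)$ and $\Psi$ has non-negative coefficients. Then
$$J=\Psi_X=\begin{pmatrix}J_0&TJ_1\\J_1/T&J_0\end{pmatrix},\qquad\det(1-J)=(1-J_0)(1-\Lambda),\qquad\Lambda=J_0+\frac{J_1^2}{1-J_0}.$$
Here $J_0(t_c)<1$. In the bipartite case, take instead $X=R$ and $J=\Lambda=J_0$. In both cases $1-\Lambda\simeq M_+$.

Let $d$ be the largest integer such that the exponents of $R(t)$ lie in one class modulo $d$. Write $f\succ f_1$ if $f\ge f_1f_2$ coefficientwise, for some non-zero series $f_2$ with non-negative coefficients. If the exponents of $f$ lie in one class, then so do those of $f_1$.

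By (2.1) and (2.3), $R\succ F_l$ for arbitrarily large $l$. Tutte's equation gives $F_l\succ F_p$ for $l\ge p+2$. So the exponents of each $F_p$ lie in one class modulo $d$. It therefore suffices to work in the sector $|t|\le t_c$, $|\arg t|\le\pi/d$.

We also have $\Lambda\succ R$, and $S\succ R$ if $S\neq0$. So each non-zero $f\in\{R,S,\Lambda\}$ satisfies $|f(t)|<f(t_c)$ in this sector, except at $t_c$.

By Section 4.3, $f(t_c)-f(t)$ is regularly varying in $t_c-t$, with an index $\theta\in(0,1)$. For $\Lambda$ we need this only when $M_+(t_c)=0$. The normalized coefficients of $f$ then lie in the domain of attraction of a positive $\theta$-stable law. Hence, for a slowly varying function $\ell$,
$$f(t_c)-f(t_ce^{-z})\sim z^\theta\ell(1/|z|)\qquad(z\to0,\ \operatorname{Re}z\ge0).$$
Since $\operatorname{Re}z^\theta\ge\cos(\pi\theta/2)|z|^\theta$, there is a small $\eta>0$ such that, throughout the sector,
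$$|f(t)|\le f(t'),\qquad t'=t_c-\eta|t_c-t|.\tag{6.1}$$

### 6.2. Control of the third derivative

Call a series $f$ *dominated* if $|f(t)|=O(f(t'))$ for $|t|<t_c$ in the sector. Sums and products of dominated series with non-negative coefficients are dominated.

By (6.1), every series in $X$ with non-negative coefficients is dominated, with constant 1. By (4.1), this applies to $\dot F_p$ and $\dot g_k$, and hence to $\Psi_t$ and $\Psi_{tX}$.

By (6.1) for $\Lambda$, the entries of $(1-J)^{-1}$ are $O(1/M_+(t'))$; this is immediate if $M_+(t_c)>0$. So they are dominated. It follows that $\dot X=(1-J)^{-1}\Psi_t$ is dominated. So is $\ddot F_p=\Phi_p'(X)\dot X$, uniformly in $p$, and therefore so is $\Psi_{tt}$.

Next consider
$$\ddot X=(1-J)^{-1}\big(\Psi_{tt}+2\Psi_{tX}\dot X+\Psi_{XX}(\dot X,\dot X)\big).$$
Entrywise, $J(t_c)-J(t')=O(M_+(t'))$, because $J_0$ and $J_1$ increase, $M_+\geq 0$ and $\epsilon=O(M_+)$. Each component of $X(t_c)-X(t')$ is $\simeq\epsilon(t')$. Convexity then gives
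$$|\Psi_{XX}(t,X(t))|\le\Psi_{XX}(t_c,X(t'))=O\big(M_+(t')/\epsilon(t')\big).$$
So the last term contributes $O(|\dot X(t')|^2/\epsilon(t'))$ to $\ddot X$. By the monotone density theorem, this has the same order as each component of $\ddot X(t')$.

Thus $\ddot X$ is dominated. So is the third derivative $F_p'''=\Phi_p''(\dot X,\dot X)+\Phi_p'\ddot X$.

### 6.3. Cauchy's formula

By (4.8), (4.9) and the monotone density theorem, $F_p'''\simeq\ddot F_p/(t_c-t)$. This is regularly varying with index $-\tau$, where $\tau=2+\gamma_{\rm str}>1$. By Vitali's theorem,
$$\frac{F_p'''(t_ce^{-z/N})}{F_p'''(t_ce^{-1/N})}\longrightarrow z^{-\tau}\qquad(\operatorname{Re}z>0).$$
For $z=1+iy$ with $|y|\le\pi N/d$, domination and Potter's bounds make this ratio $O((1+|y|)^{-\tau'})$ for some $\tau'>1$.

Apply Cauchy's formula on the circle of radius $t_ce^{-1/N}$. Along the allowed residue class, dominated convergence gives
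$$[t^N]F_p'''\sim\frac{d\,t_c^{-N}}{N}\,F_p'''(t_ce^{-1/N})\cdot\frac1{2\pi}\int_{\mathbb R}\frac{e^{1+iy}\,dy}{(1+iy)^{\tau}} .$$
The last factor is the reciprocal of Euler's Gamma function at $\tau$, hence positive. Integrating three times gives the stated asymptotics of $[t^N]F_p$. This completes the proof of Theorem 1. ∎

## 7. Conclusion and discussion

Additional poles in the ring generating function create no new perimeter exponent. The volume exponent is determined by the perimeter behaviour and by whether the mean volume is finite. On quadrangulations with $n\le2$ the mean volume is always finite, so the two-pole model of [1] has only the three usual critical classes. Its dense phase does disappear when $n>1$ and turns are strongly favoured.

Our solution of that model consists of integrals of explicit series. We have not obtained a closed form in classical special functions. We also used the symmetry between the two sides of a loop in an essential way, and non-symmetric weights can change the relation between $a$ and $n$ [2, Section 7.1]. A classification without this symmetry remains to be done.

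## References

[1] G. Borot, J. Bouttier and E. Guitter, *More on the O(n) model on random maps via nested loops: loops with bending energy*, J. Phys. A **45** (2012) 275206, arXiv:1202.5521.

[2] G. Borot, J. Bouttier and E. Guitter, *A recursive approach to the O(n) model on random maps via nested loops*, J. Phys. A **45** (2012) 045002, arXiv:1106.0153.

[3] I. Kostov, *O(n) vector model on a planar random lattice: spectrum of anomalous dimensions*, Mod. Phys. Lett. A **4** (1989) 217–226; I. Kostov and M. Staudacher, *Multicritical phases of the O(n) model on a random lattice*, Nucl. Phys. B **384** (1992) 459–483.

[4] B. Eynard and C. Kristjansen, *Exact solution of the O(n) model on a random lattice*, Nucl. Phys. B **455** (1995) 577–618; *More on the exact solution of the O(n) model on a random lattice and an investigation of the case |n|>2*, Nucl. Phys. B **466** (1996) 463–487.

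[5] T. Budd, with an appendix by L. Chen, *The peeling process on random planar maps coupled to an O(n) loop model*, arXiv:1809.02012.

[6] G. Borot, J. Bouttier and B. Duplantier, *Nesting statistics in the O(n) loop model on random planar maps*, arXiv:1605.02239.

[7] A. Korzhenkova, *The exploration process of critical Boltzmann planar maps decorated by a triangular O(n) loop model*, arXiv:2112.11576.

[8] É. Aïdékon, W. Da Silva and X. Hu, *The scaling limit of the volume of loop O(n) quadrangulations*, arXiv:2402.04827.

[9] E. Kammerer, *Gaskets of O(2) loop-decorated random planar maps*, arXiv:2411.05541.

[10] W. Da Silva, X. Hu, E. Powell and M. D. Wong, *Scaling limits of critical FK-decorated random planar maps with q=4*, arXiv:2511.21480; N. Berestycki and W. Da Silva, *The self-dual point of Fortuin–Kasteleyn planar maps is critical*, arXiv:2512.05867.

[11] S. Das, A. Dhar, A. Sengupta and S. Wadia, *New critical behavior in d=0 large-N matrix models*, Mod. Phys. Lett. A **5** (1990) 1041; I. Klebanov, *Touching random surfaces and Liouville gravity*, Phys. Rev. D **51** (1995) 1836.

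[12] B. Durhuus and C. Kristjansen, *Phase structure of the O(n) model on a random lattice for n>2*, Nucl. Phys. B **483** (1997) 535.

[13] B. Duplantier and E. Guitter, *Liouville quantum duality and random planar maps*, arXiv:2507.12203.

[14] P. Flajolet and R. Sedgewick, *Analytic Combinatorics*, Cambridge University Press (2009), Chapter VI.

[15] N. Bingham, C. Goldie and J. Teugels, *Regular Variation*, Cambridge University Press (1987), Sections 1.5, 1.7 and 8.3.
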